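\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\dH}{d_{\mathrm H}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks[1]
\title{The continuum limit of iterated Steiner symmetrization is Newtonian repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

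\begin{abstract}
We prove that if a convex body is symmetrized in small steps along any uniformly distributed sequence of directions, then in the limit it evolves like a uniformly charged cloud under its own repulsion, rescaled to constant volume. Consequently, spreading patches of the Newtonian aggregation equation remain convex in every dimension, satisfy a comparison principle, and improve the classical isoperimetric ratios monotonically. Moreover, the limit flow regularizes: every convex body, polytopes included, immediately becomes $C^1$ and uniformly convex, and its radii of curvature converge in $L^p$ to those of a ball. We also find the exact rate of convergence in the Hausdorff metric.
\end{abstract}

\section{Introduction}

Steiner introduced his symmetrization to deform a convex body towards a ball while keeping its volume and lowering its surface area. P\'olya and Szeg\H o~\cite{ps} showed that the same operation improves many quantities from mathematical physics, and they observed that it can be carried out gradually, by sliding the chords only part of the way. Their continuous symmetrization was later extended to sets and functions by Brock~\cite{brock1,brock2}. In all its forms, the operation treats one direction at a time, so that a sequence of directions has to be chosen in order to reach a ball.

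This choice matters. Random directions lead to a ball almost surely, by a theorem of Mani-Levitska~\cite{mani}, and rates of convergence were obtained by Klartag~\cite{klartag} and by Burchard and Fortier~\cite{bf}. On the other hand, Bianchi, Burchard, Gronchi, and Vol\v{c}i\v{c}~\cite{bbgv} showed that the symmetrals may fail to converge even along a uniformly distributed sequence; see also~\cite{ab}. Recently, Ulivelli~\cite{ulivelli} proved that the symmetrals of a convex body always converge up to rotations, with a limit which depends on the directions. One may therefore ask whether there is a canonical process behind all these, which symmetrizes in every direction at once. In this paper we show that there is, and that it is a known evolution from a different field.

The evolution in question is the aggregation equation with Newtonian repulsion,
\begin{equation}\label{eq:pde}
\partial_s\varrho+\dive\bigl(\varrho\,(k*\varrho)\bigr)=0,\qquad k(z)=c_n\frac{z}{|z|^n},\qquad c_n=\frac1{\mathcal H^{n-1}(\Sn)}.
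\end{equation}
It is the gradient flow of the Coulomb energy and a mean-field model for vortices in superconductors~\cite{lz,sv}. Bounded, compactly supported initial data have a unique bounded, compactly supported solution, and an indicator function evolves as $\varrho=(1+s)^{-1}\mathbf 1_{\Omega_s}$. Bertozzi, Laurent, and L\'eger~\cite{bll} proved that these patches $\Omega_s$, once rescaled, converge to a ball in $L^1$. Bertozzi, Garnett, Laurent, and Verdera~\cite{bglv} proved that $C^{1,\alpha}$ regularity of the boundary persists, and Cantero and Maga\~na~\cite{cm} recently did the same for $C^2$ regularity in the plane. The equation is nonlocal and has no comparison principle in general. As far as we know, neither the preservation of convexity nor a link with Steiner symmetrization has been established for it.

The identification is useful in both directions. Symmetrization gives convexity, comparison, and a large family of monotone quantities for~\eqref{eq:pde}. The equation, in turn, shows that the limit process does something that no finite sequence of symmetrizations can do: it removes all the faces and corners of a polytope.

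\medskip
\paragraph{Main result.}
Throughout, $n\geq2$ and $\K^n$ is the family of compact convex subsets of $\R^n$ with non-empty interior, with the Hausdorff metric $\dH$. We write $|A|$ for volume, $B^n$ for the unit ball, and $\sigma$ for the uniform probability measure on $\Sn$. A sequence $(u_m)\subset\Sn$ is uniformly distributed if $\frac1m\sum_{j\leq m}\delta_{u_j}\to\sigma$ weakly.

For $u\in\Sn$ and $\tau\geq0$, the body $S_u^\tau K$ is obtained by translating each chord of $K$ parallel to $u$ along itself, so that the height of its midpoint over $u^\perp$ is multiplied by $e^{-\tau}$. Thus $\tau=\infty$ gives the Steiner symmetral $S_uK$.

For a bounded measurable set $A$, put
\[
E_A(x)=\int_Ak(x-y)\,dy,\qquad v_A(x)=E_A(x)-\frac xn.
\]
A \emph{Newtonian patch} is a family of measurable sets $(A_t)_{t\geq0}$, uniformly bounded on bounded time intervals and with $t\mapsto\mathbf 1_{A_t}$ continuous in $L^1$, such that
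\begin{equation}\label{eq:patch}
\int_{A_t}\varphi-\int_{A_0}\varphi=\int_0^t\!\int_{A_s}v_{A_s}\cdot\nabla\varphi\,dx\,ds
\qquad\text{for all }\varphi\in C^1(\R^n),\ t\geq0.
\end{equation}
By a change of variables, this says that $(1+s)^{-1}\mathbf 1_{\Omega_s}$ is a weak solution of~\eqref{eq:pde}, where
\begin{equation}\label{eq:scaling}
\Omega_s=(1+s)^{1/n}A_{\log(1+s)}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $K\in\K^n$ and let $(u_m)\subset\Sn$ be uniformly distributed. Then the limit
\[
\Phi_tK=\lim_{m\to\infty}S_{u_m}^{t/m}\cdots S_{u_1}^{t/m}K
\]
exists in $\K^n$ for every $t\geq0$ and does not depend on $(u_m)$. The family $(\Phi_tK)$ is, up to null sets, the only Newtonian patch starting from $K$.

If $K$ is normalized so that $|K|=|B^n|$ and its centroid is the origin, then the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For every $t>0$, the body $\Phi_tK$ has $C^1$ boundary and slides freely inside a ball of some radius $R(t)$. One can take $R(t)\leq1+Ce^{-ct}$ for $t\geq1$, with $c,C>0$ depending on $K$.
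\item Denote the radial function of $\Phi_tK$ by $1+f_t$. Then $e^{2t/(n+2)}f_t$ converges uniformly as $t\to\infty$. The limit is non-zero for some $K$, and for $n\geq3$ it is a spherical harmonic of degree two. In particular,
\[
\dH(\Phi_tK,B^n)\leq Ce^{-2t/(n+2)},
\]
and the exponent is optimal.
\item The principal radii of curvature of $\Phi_tK$ converge to $1$ exponentially fast in $L^p(\Sn)$, for every $p<\infty$.
\end{enumerate}
\end{theorem}

The normalization is no restriction, by~\eqref{eq:invariance} below. The regularity statements are sharp, in the sense that (i) fails for $C^{1,\alpha}$ and (iii) fails for $p=\infty$ (Remark~\ref{rem:sharp}). For the aggregation equation we obtain the following.

\begin{corollary}\label{cor:pde}
For $K\in\K^n$, let $(1+s)^{-1}\mathbf 1_{\Omega_s(K)}$ be the solution of~\eqref{eq:pde} with initial datum $\mathbf 1_K$. Then $\Omega_s(K)$ is convex for all $s\geq0$. If $K,L\in\K^n$, then
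\[
K\subseteq L\ \Longrightarrow\ \Omega_s(K)\subseteq\Omega_s(L),
\qquad\text{and}\qquad
\Omega_s(K)+\Omega_s(L)\subseteq\Omega_s(K+L).
\]
If $F:\K^n\to\R$ is continuous and is not increased by any $S_u^\tau$, then $F((1+s)^{-1/n}\Omega_s(K))$ is non-increasing in $s$.
\end{corollary}

The bodies $S_u^\tau K$ belong to the parallel chord movement joining $K$ to its mirror image. The last statement therefore covers every continuous, reflection invariant functional which is convex along such movements. Examples are the surface area and the other intrinsic volumes~\cite{shephard}, and the reciprocal of the volume product~\cite{mr}. It also covers the first Dirichlet eigenvalue~\cite{ps,brock2}.

\medskip
\paragraph{Structure of the paper.}
Section~\ref{sec:limit} identifies the limit, proves Corollary~\ref{cor:pde}, and works out the case of ellipses. Statements (i)--(iii) are proved in Section~\ref{sec:reg}. In Section~\ref{sec:final} we discuss their sharpness, and we show that the continuum limit also exists for arbitrary sets and functions.

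\section{The continuum limit}\label{sec:limit}

Our reference for convex bodies is~\cite{schneider}, and $h_K$ denotes the support function. For a non-zero vector $u$ and a point $x$ such that $x+\R u$ meets $K$, let
\[
\ell_K(x,u)=\max\{s\in\R:x+su\in K\}.
\]
This is a concave function of $x$. Polar coordinates centred at $x\in K$ give
\begin{equation}\label{eq:polar}
E_K(x)=-\int_{\Sn}\ell_K(x,u)\,u\,d\sigma(u).
\end{equation}
With $\lambda=(1+e^{-\tau})/2$, we can write
\begin{equation}\label{eq:rep}
S_u^\tau K=\bigl\{y+(\lambda s-(1-\lambda)s')u:\ y\in u^\perp,\ y+su\in K,\ y+s'u\in K\bigr\}.
\end{equation}
Hence $S_u^\tau$ preserves convexity and inclusions, and $S_u^\tau K+S_u^\tau L\subseteq S_u^\tau(K+L)$. It also preserves volume, fixes centred balls, and is a semigroup in $\tau$.

Given $(u_m)$ and a step $\tau>0$, define
\begin{equation}\label{eq:process}
u^\tau(t)=u_{j+1},\qquad K^\tau_t=S_{u_{j+1}}^{t-j\tau}S_{u_j}^\tau\cdots S_{u_1}^\tau K
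\qquad\text{for }j\tau\leq t<(j+1)\tau.
\end{equation}
In this section we prove the first part of Theorem~\ref{thm:main}, in the following form.

\begin{theorem}\label{thm:limit}
Every $K\in\K^n$ is the initial set of a Newtonian patch $(K_t)\subset\K^n$, and up to null sets there is no other Newtonian patch starting from $K$. If $(u_m)$ is uniformly distributed, then $K^\tau_t\to K_t$ as $\tau\to0$, locally uniformly in $t$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:limit}}

We first collect some standard facts on Newtonian patches. Let $A$ be bounded and $|z|\leq r$. Estimating the kernel directly on the ball $B(x,2r)$, and by Taylor's formula outside it, gives
\begin{equation}\label{eq:strain}
v_A(x+z)-v_A(x)=\Bigl(\int_{A\setminus B(x,2r)}Dk(x-y)\,dy\Bigr)z+O(r),
\qquad
Dk(y)=\frac{c_n}{|y|^n}\Bigl(\Id-n\frac{y\otimes y}{|y|^2}\Bigr).
\end{equation}
In particular, with $C$ depending only on $n$ and $|A|$,
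\begin{equation}\label{eq:loglip}
|v_A(x+z)-v_A(x)|\leq C|z|\bigl(1+\log_+(1/|z|)\bigr).
\end{equation}
Along a Newtonian patch the volume is constant and $v_{A_t}(x)$ is continuous in $(x,t)$. By~\eqref{eq:loglip}, this field generates a flow of homeomorphisms $X_t$ of $\R^n$. By uniqueness for the linear continuity equation with a log-Lipschitz field~\cite{ambrosio}, $X_t$ pushes $\mathbf 1_{A_0}dx$ forward to $\mathbf 1_{A_t}dx$, and so maps the support of the first measure onto that of the second. If the patch consists of bodies $K_t\in\K^n$, we call it a \emph{convex patch}. In that case $K_t=X_t(K_0)$ and $\partial K_t=X_t(\partial K_0)$. Finally, if $(A_t)$ is a Newtonian patch, then so is
\begin{equation}\label{eq:invariance}
\bigl(\lambda QA_t+e^{-t/n}b\bigr)_{t\geq0},\qquad\lambda>0,\ Q\in O(n),\ b\in\R^n.
\end{equation}

The next lemma says that a point moving inside a convex patch can reach the boundary only if it is at least as fast as the boundary.

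\begin{lemma}\label{lem:touch}
Let $(K_t)$ be a convex patch, $t>0$, and $x\in\partial K_t$. Suppose that there are points $y(\tau)\in K_{t-\tau}$ with $y(\tau)=x-\tau p+o(\tau)$ as $\tau\downarrow0$. Then $v_{K_t}(x)\cdot\nu\leq p\cdot\nu$ for some outer unit normal $\nu$ of $K_t$ at $x$.
\end{lemma}

\begin{proof}
Put $w=v_{K_t}(x)-p$ and suppose that $w\cdot\nu>0$ for all such $\nu$. By the separation theorem, $x-sw\in\inte K_t$ for some $s>0$. Hence a fixed ball $B(x-sw,\delta)$ lies in $K_{t-\tau}$ for all small $\tau$, and $K_{t-\tau}$ contains
\[
\Bigl(1-\frac\tau s\Bigr)y(\tau)+\frac\tau sB(x-sw,\delta).
\]
This is a ball of radius $\delta\tau/s$ with centre $x-\tau v_{K_t}(x)+o(\tau)$. For small $\tau$, its interior contains the position at time $t-\tau$ of the trajectory which reaches $x$ at time $t$. This is impossible, because that trajectory stays on the boundary.
\end{proof}

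\begin{proposition}\label{prop:comparison}
Let $(K_t)$ be a convex patch and let $(A_t)$ be any Newtonian patch. If $A_0\subseteq K_0$, then $A_t\subseteq K_t$ up to null sets, for every $t\geq0$.
\end{proposition}

\begin{proof}
Fix $b\in\inte K_0$ and $\lambda>1$. By~\eqref{eq:invariance}, $L_t=\lambda K_t-(\lambda-1)e^{-t/n}b$ is a convex patch, and $K_0\subset\inte L_0$. Suppose that the support of $\mathbf 1_{A_t}dx$ meets $\partial L_t$ for the first time at $t>0$, at a point $x$. Up to a null set, $A_t\subseteq L_t$. We apply Lemma~\ref{lem:touch} to $(L_t)$ and to the trajectory of $(A_t)$ through $x$, for which $p=v_{A_t}(x)$. It gives an outer normal $\nu$ of $L_t$ at $x$ such that
\[
0\geq\bigl(v_{L_t}(x)-v_{A_t}(x)\bigr)\cdot\nu=\int_{L_t\setminus A_t}k(x-y)\cdot\nu\,dy.
\]
The integrand is positive on $\inte L_t$ and $|L_t|>|A_t|$, a contradiction. Thus the support stays in $L_t$, and we let $\lambda\to1$.
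\end{proof}

Since volume is conserved, the uniqueness claim in Theorem~\ref{thm:limit} follows once we have one convex patch starting from $K$. It comes from the identity below, on which the paper rests. For $x\in L\in\K^n$, the midpoint of the chord of $L$ through $x$ in direction $u$ has height
\[
\gamma_L(x,u)=x\cdot u+\tfrac12\bigl(\ell_L(x,u)-\ell_L(x,-u)\bigr).
\]
Under $S_u^\tau$, the point $x$ starts to move with velocity $-\gamma_L(x,u)u$. By~\eqref{eq:polar} and $\int u\otimes u\,d\sigma=\Id/n$, the mean of these velocities is
\begin{equation}\label{eq:key}
-\int_{\Sn}\gamma_L(x,u)\,u\,d\sigma(u)=E_L(x)-\frac xn=v_L(x).
\end{equation}

Choose $a$ with $K\subseteq aB^n$. All the bodies $K^\tau_t$ belong to the compact family $\mathcal M$ of convex bodies of volume $|K|$ contained in $aB^n$, and $\dH(K^\tau_t,K^\tau_s)\leq a|t-s|$. By the Arzel\`a--Ascoli theorem, every sequence of steps $\tau\to0$ has a subsequence along which $K^\tau_t$ converges, locally uniformly, to a continuous curve $(K_t)\subset\mathcal M$. For $\varphi\in C^1(\R^n)$ we have
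\[
\int_{K^\tau_t}\varphi-\int_K\varphi=\int_0^tg\bigl(K^\tau_s,u^\tau(s)\bigr)\,ds,
\qquad
g(L,u)=-\int_L\gamma_L(x,u)\,u\cdot\nabla\varphi(x)\,dx.
\]
The function $\ell_L(x,u)$ is bounded, and it is continuous in $(L,u)$ when $x\in\inte L$. Hence $g$ is continuous on $\mathcal M\times\Sn$, by dominated convergence. Moreover, for every continuous function $G$,
\begin{equation}\label{eq:equi}
\int_0^tG\bigl(s,u^\tau(s)\bigr)\,ds\longrightarrow\int_0^t\!\int_{\Sn}G(s,u)\,d\sigma(u)\,ds\qquad\text{as }\tau\to0.
\end{equation}
Indeed, this is the definition of uniform distribution when $G$ does not depend on $s$, and the general case follows by approximation with step functions in $s$. Taking $G(s,u)=g(K_s,u)$ and using~\eqref{eq:key}, we find that $(K_t)$ satisfies~\eqref{eq:patch}.

Thus every subsequential limit is a convex patch starting from $K$. By Proposition~\ref{prop:comparison} there is only one, and Theorem~\ref{thm:limit} is proved. \qed

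\medskip
We set $\Phi_tK=K_t$. By uniqueness, $\Phi_{t+s}=\Phi_t\Phi_s$.

\begin{proof}[Proof of Corollary~\ref{cor:pde}]
By~\eqref{eq:scaling}, $\Omega_s(K)=(1+s)^{1/n}\Phi_{\log(1+s)}K$, which is convex. The two inclusions hold for each $S_u^\tau$ by~\eqref{eq:rep}, hence for their compositions, and they pass to the limit. In the same way $F(\Phi_tK)\leq F(K)$, and monotonicity follows from the semigroup property.
\end{proof}

\subsection{A 2-dimensional example: Ellipses}

Inside a centred ellipse with semiaxes $a\geq b$ along the coordinate axes, the Newtonian field is linear and equals $(bx_1,ax_2)/(a+b)$. Ellipses therefore remain ellipses, with
\[
a'=\frac{ab}{a+b}-\frac a2,\qquad b'=\frac{ab}{a+b}-\frac b2.
\]
The product $ab$ is constant and $a(t)-b(t)=(a(0)-b(0))e^{-t/2}$. This is the rate in Theorem~\ref{thm:main}(ii) for $n=2$. The axes do not turn. In contrast, it is the turning of the axes which prevents convergence of the full Steiner symmetrals of an ellipse in~\cite{ulivelli}.

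\section{Regularity and asymptotic shape}\label{sec:reg}

In this section $K_t=\Phi_tK$, where $|K|=|B^n|$ and the centroid of $K$ is the origin. Since $k$ is odd, \eqref{eq:patch} with $\varphi$ linear shows that the centroid stays at the origin. We first prove that faces and corners disappear, then we find the rate of convergence, and finally we use both results to estimate the curvature. The letters $c$ and $C$ denote positive constants whose values may change from line to line.

\subsection{Faces and corners disappear}

\begin{proposition}\label{prop:strict}
For every $t>0$, the body $K_t$ is strictly convex.
\end{proposition}

\begin{proof}
Write $\ell=\ell_{K_t}$. Suppose that $\partial K_t$ contains a segment with endpoints $x_0\neq x_1$ and midpoint $x$. We apply Lemma~\ref{lem:touch} to the midpoint of the trajectories through $x_0$ and $x_1$. It gives an outer normal $\nu$ at $x$, which is also normal at $x_0$ and $x_1$, such that
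\[
0\geq\bigl(2v_{K_t}(x)-v_{K_t}(x_0)-v_{K_t}(x_1)\bigr)\cdot\nu
=\int_{\{u\cdot\nu<0\}}\bigl(2\ell(x,u)-\ell(x_0,u)-\ell(x_1,u)\bigr)|u\cdot\nu|\,d\sigma(u).
\]
By concavity the integrand is non-negative, so it vanishes almost everywhere.

Choose an extreme point $z$ of $K_t$ with $(z-x)\cdot\nu<0$. There are interior points $z_j\to z$ such that the integrand vanishes at $w_j=(z_j-x)/|z_j-x|$. Since $z$ is extreme, the endpoints $x+\ell(x,w_j)w_j$ converge to $z$. They are the midpoints of the pairs $x_i+\ell(x_i,w_j)w_j\in K_t$, $i=0,1$. Again by extremality, both members of the pair converge to $z$. Therefore $x_1-x_0$ is parallel to $z-x$. This is impossible, as the first vector is orthogonal to $\nu$ and the second is not.
\end{proof}

Corners are removed by the logarithmically large strain which they create. A similar mechanism is known for vortex patches; see~\cite{ej}. Here convexity allows a short argument.

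\begin{proposition}\label{prop:smooth}
For every $t>0$, the boundary of $K_t$ is of class $C^1$.
\end{proposition}

\begin{proof}
Let $x\in\partial K_t$ and let $T$ be the closed cone generated by $K_t-x$. We have to show that $T$ is a half-space. If it is not, then $\partial T$ is not contained in the subspace $T\cap(-T)$, so there is a unit vector $\xi\in\partial T$ with $-\xi\notin T$. Let $\nu$ be an outer unit normal of $T$ at $\xi$, so that $\nu\cdot\xi=0$, and put
\[
P=\int_{T\cap\Sn}(\Id-n\,u\otimes u)\,d\sigma(u).
\]
Then $\nu\cdot P\xi$ is a positive multiple of $\int_T|\nu\cdot y|\,(\xi\cdot y)\,e^{-|y|^2/2}\,dy$. A line parallel to $\xi$ which meets $T$ does so in a half-line $\{\xi\cdot y\geq b\}$ with $b$ finite. On this line $\nu\cdot y$ is constant, and $\int_b^\infty se^{-s^2/2}\,ds>0$. Hence
\begin{equation}\label{eq:opening}
\nu\cdot P\xi>0.
\end{equation}

We now follow the flow backwards. Let $Y_\tau=X_{t-\tau}\circ X_t^{-1}$, and put
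\[
Z_\tau(z)=Y_\tau(x+z)-Y_\tau(x),\qquad D_\tau=K_{t-\tau}-Y_\tau(x)=Z_\tau(D_0).
\]
Fix a small $s>0$. We shall let $r\to0$, writing $\Lambda=\log(1/r)$ and $\tau_r=s/\Lambda$. The constants below do not depend on $r$ and $s$. By~\eqref{eq:loglip}, $|\partial_\tau Z_\tau|\leq C\Lambda\max\{|Z_\tau|,r\}$, so Gronwall's inequality gives
\begin{equation}\label{eq:displacement}
|Z_\tau(z)-z|\leq Cs\max\{|z|,r\}\qquad\text{for }0\leq\tau\leq\tau_r.
\end{equation}
Every point of $D_\tau\triangle D_0$ lies on $\partial D_{\tau'}=Z_{\tau'}(\partial D_0)$ for some $\tau'\leq\tau$. Consequently, for $\rho\geq r$ and $\tau\leq\tau_r$, the part of $D_\tau\triangle D_0$ in the annulus $\{\rho\leq|z|\leq2\rho\}$ lies within distance $Cs\rho$ of the convex surface $\partial D_0$, and has volume at most $Cs\rho^n$. Summing over $O(\Lambda)$ dyadic annuli, we obtain
\begin{equation}\label{eq:P}
\int_{D_\tau\setminus4rB^n}Dk=\int_{D_0\setminus4rB^n}Dk+O(s\Lambda)=\Lambda\bigl(P+O(s)+o(1)\bigr).
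\end{equation}
In the last step we used polar coordinates and the fact that $\rho^{-1}D_0$ increases to $T$, up to its boundary, as $\rho\to0$.

Let $\xi'\in\inte T$ be a unit vector. Some positive multiple of $\xi'$ lies in $\inte D_0$, and hence in $D_\tau$ for all small $\tau$. Since $D_\tau$ is convex and contains the origin, $r\xi'\in D_{\tau_r}$ for small $r$. Thus $r\xi'=Z_{\tau_r}(z)$ for some $z\in D_0\subseteq T$. By~\eqref{eq:displacement}, $Z_\tau(z)=r\xi'+O(sr)$ for $\tau\leq\tau_r$. Then~\eqref{eq:strain} and~\eqref{eq:P} give
\[
\partial_\tau Z_\tau(z)=-\Lambda r\bigl(P\xi'+O(s)+o(1)\bigr),
\qquad\text{whence}\qquad
\frac zr=\xi'+sP\xi'+O(s^2)+o(1).
\]
As $z\cdot\nu\leq0$, letting $r\to0$ and then $\xi'\to\xi$ yields $s\,\nu\cdot P\xi\leq Cs^2$. For small $s$ this contradicts~\eqref{eq:opening}.
\end{proof}

\subsection{The rate of convergence}

In this subsection we prove Theorem~\ref{thm:main}(ii). Convergence to the ball follows from the usual computation with the second moment $J(A)=\int_A|x|^2\,dx$. By~\eqref{eq:patch} and symmetry,
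\[
\frac d{dt}J(K_t)=c_n\int_{K_t}\int_{K_t}|x-y|^{2-n}\,dx\,dy-\frac2nJ(K_t).
\]
By the Riesz rearrangement inequality, the double integral is at most its value for $B^n$. For $B^n$ the right-hand side vanishes, since $v_{B^n}=0$ on $B^n$. Therefore
\[
\int_{K_t\triangle B^n}\bigl||x|^2-1\bigr|\,dx=J(K_t)-J(B^n)\leq e^{-2t/n}\bigl(J(K)-J(B^n)\bigr),
\]
and $K_t\to B^n$ by the Blaschke selection theorem.

To get the exact rate, we linearize in the supremum norm $\|\cdot\|$. This is possible because convexity controls the gradient. For $f\in C(\Sn)$, let
\[
\mathcal Lf(\theta)=\frac12\int_{\Sn}\frac{f(\theta)-f(u)}{|\theta-u|^{n-2}}\,d\sigma(u).
\]

\begin{lemma}\label{lem:linear}
If $t>0$ and $\|f_t\|\leq1/2$, then $\|\partial_tf_t+\mathcal Lf_t\|\leq C\|f_t\|^{5/4}$, where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Write $f=f_t$, $\eps=\|f\|$, and $v=v_{K_t}$. Fix $\theta\in\Sn$ and put $r=1+f(\theta)$ and $x=r\theta$. By Proposition~\ref{prop:smooth} and convexity, the spherical gradient $\nabla f_t(\theta)$ is continuous in $(\theta,t)$. Differentiating along the trajectory through $x$ gives
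\begin{equation}\label{eq:radial}
\partial_tf(\theta)=v(x)\cdot\theta-r^{-1}v(x)\cdot\nabla f(\theta).
\end{equation}
The outer normal $\nu$ at $x$ satisfies $\theta\cdot\nu=h_{K_t}(\nu)/r\geq(1-\eps)/(1+\eps)$, and so $|\nabla f|\leq C\sqrt\eps$. With $d=|\theta-u|$, it follows that
\[
|f(u)-f(\theta)|\leq C\min\{\eps,\sqrt\eps\,d\}\leq C\eps^{3/4}d^{1/2}.
\]
Since $E_{rB^n}(x)=x/n$, we have
\[
v(x)=E_{K_t}(x)-E_{rB^n}(x)=\int_{\Sn}\int_r^{1+f(u)}\frac{r\theta-su}{|r\theta-su|^n}\,s^{n-1}\,ds\,d\sigma(u).
\]
At $s=r$ the integrand equals $(\theta-u)/d^n$. Its derivative in $s$ is $O(d^{-n})$, because $|r\theta-su|\geq d/2$. As $\int\min\{\eps^2,\eps d^2\}d^{-n}\,d\sigma\leq C\eps^{3/2}$, we obtain
\[
v(x)=\int_{\Sn}\bigl(f(u)-f(\theta)\bigr)\frac{\theta-u}{d^n}\,d\sigma(u)+O(\eps^{3/2}).
\]
In particular $|v(x)|\leq C\eps^{3/4}$, so the last term in~\eqref{eq:radial} is $O(\eps^{5/4})$. The identity $(\theta-u)\cdot\theta=d^2/2$ completes the proof.
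\end{proof}

We have $\mathcal L=\frac12(\Id-\mathcal G)$, where $\mathcal G$ is the compact operator on $C(\Sn)$ with kernel $|\theta-u|^{2-n}$. It is classical that $\mathcal G$ fixes the constants and multiplies spherical harmonics of degree $j\geq1$ by $(n-2)/(n-2+2j)$. On these, $\mathcal L$ has the eigenvalue $j/(n-2+2j)$. Let $\pi$ be the projection which removes the degrees $0$ and $1$, and put $\beta=2/(n+2)$. On $\pi C(\Sn)$ we have
\begin{equation}\label{eq:semigroup}
e^{\beta t}e^{-t\mathcal L}\longrightarrow\Pi\qquad\text{in operator norm, as }t\to\infty.
\end{equation}
For $n=2$ this holds with $\Pi=\Id$, since there $\mathcal L=\frac12\Id$. For $n\geq3$, $\Pi$ is the projection onto degree two, since the rest of the spectrum lies in $[3/(n+4),1/2]$.

The normalization gives $\int(1+f_t)^n\,d\sigma=1$ and $\int(1+f_t)^{n+1}\theta\,d\sigma=0$, and hence $\|f_t-\pi f_t\|\leq C\|f_t\|^2$. Suppose that $\eps=\|f_{t_0}\|$ is small, which is the case for large $t_0$. As long as $\|f_t\|$ remains below a dimensional constant, we have $\|f_t\|\leq2\|\pi f_t\|$, and Lemma~\ref{lem:linear} gives
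\[
\pi f_t=e^{-(t-t_0)\mathcal L}\pi f_{t_0}+\int_{t_0}^te^{-(t-s)\mathcal L}N_s\,ds,\qquad\|N_s\|\leq C\|\pi f_s\|^{5/4}.
\]
Thus $M(t)=\sup_{t_0\leq s\leq t}e^{\beta(s-t_0)}\|\pi f_s\|$ satisfies $M\leq C\eps+CM^{5/4}$. By continuity, $M(t)\leq2C\eps$ for all $t\geq t_0$. Now~\eqref{eq:semigroup} and dominated convergence show that, uniformly on $\Sn$,
\[
e^{\beta(t-t_0)}f_t\longrightarrow\Pi\pi f_{t_0}+\int_{t_0}^\infty e^{\beta(s-t_0)}\Pi N_s\,ds=\Pi\pi f_{t_0}+O(\eps^{5/4}).
\]
If $K$ is an ellipsoid with $f_0(\theta)=\eps(\theta_1^2-\theta_2^2)+O(\eps^2)$ and $\eps$ is small, we may take $t_0=0$, and the limit is not zero. This proves Theorem~\ref{thm:main}(ii).

\subsection{Bounding the radii of curvature}

We now compare $K_t$ with the Minkowski average of two slightly rotated copies of itself. This is a version of the maximum principle for second differences, familiar from concave fully nonlinear equations~\cite{cc}. It applies because $\Phi_t$, unlike a single symmetrization, commutes with rotations.

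Fix $t_0>0$. By the preceding results, $\F=\{K_t:t\geq t_0\}\cup\{B^n\}$ is a compact family of strictly convex $C^1$ bodies, all containing a fixed ball about the origin. In this subsection constants depend only on $\F$. For a strictly convex body $L$, let $x_L(\nu)$ be the boundary point with outer unit normal $\nu$, and put $V_L(\nu)=E_L(x_L(\nu))\cdot\nu$. The maximum in $h_{K_t}(\nu)=\max_{y\in K}X_t(y)\cdot\nu$ is attained at a single point, and so
\begin{equation}\label{eq:support}
\partial_th_{K_t}=V_{K_t}-\frac1nh_{K_t}\qquad\text{for }t>0.
\end{equation}
Let $Q_\eps$ be the rotation by the angle $\eps$ in a given $2$-plane. Our estimates will be uniform in this plane. For $L\in\F$, put $L^\pm=Q_{\pm\eps}L$ and
\begin{equation}\label{eq:m}
1+m=\max_{\Sn}\frac{h_{L^+}+h_{L^-}}{2h_L},\qquad\mu=\frac m{\eps^2},\qquad\eta=\dH(L,B^n).
\end{equation}
The three support functions have the same mean, so $m\geq0$.

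\begin{lemma}\label{lem:second}
There are $c,C,\eps_0>0$ with the following property. If $L\in\F$, $0<\eps\leq\eps_0$, and the maximum in~\eqref{eq:m} is attained at $\nu$, then
\begin{equation}\label{eq:second}
\frac{V_{L^+}(\nu)+V_{L^-}(\nu)}2-(1+m)V_L(\nu)\leq\eps^2\bigl(-c\mu-c(\mu-C)_+^2+C\eta\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Put $x=x_L(\nu)$, $\bar x=(1+m)x$, and $x^\pm=x_{L^\pm}(\nu)$. The body $(L^++L^-)/2$ is contained in $(1+m)L$ and touches it in the direction $\nu$. By strict convexity, $x^\pm=\bar x\pm e$ for some vector $e$. By compactness of $\F$, both $m$ and $e$ tend to zero with $\eps$, uniformly in $L$ and $\nu$.

\emph{Step 1: Localization.} In the coordinates $y=x+s(\theta-\nu)$, with $s>0$ and $\theta\in\nu^\perp$,
\[
V_L(\nu)=\int_{\nu^\perp}\ell_L(x,\theta-\nu)\,w(\theta)\,d\theta,\qquad w(\theta)=c_n(1+|\theta|^2)^{-n/2},
\]
and similarly for $L^\pm$. The inclusion above gives
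\[
\tfrac12\ell_{L^+}(x^+,\theta-\nu)+\tfrac12\ell_{L^-}(x^-,\theta-\nu)\leq(1+m)\ell_L(x,\theta-\nu).
\]
Hence, for any cutoff $0\leq\chi\leq w$, the left-hand side of~\eqref{eq:second} is at most
\begin{equation}\label{eq:H}
\frac{H(\bar x+e,\eps)+H(\bar x-e,-\eps)}2-(1+m)H(x,0),
\qquad H(z,\alpha)=\int_{\nu^\perp}\ell_{Q_\alpha L}(z,\theta-\nu)\,\chi(\theta)\,d\theta.
\end{equation}

To choose $\chi$, consider $\psi(\theta)=1/\ell_L(x,\theta-\nu)$. This is the gauge of $L-x$ at $\theta-\nu$, so it is convex and $\psi(\theta)\geq|\theta|/\diam L$. Since $\F$ is a compact family of $C^1$ bodies, $\psi$ is bounded on bounded sets, uniformly in $L$ and $\nu$. We can thus fix $\Lambda\geq2$ such that $\psi(\theta)\geq\psi(\theta')+1$ whenever $|\theta|=\Lambda$ and $|\theta'|\leq1$. Let $\chi$ be smooth, radial, equal to $w$ for $|\theta|\leq\Lambda$, and zero for $|\theta|\geq2\Lambda$. Along any line meeting the unit ball of $\nu^\perp$, the slope of $\psi$ increases by at least $2/\Lambda$ within $\{|\theta|\leq\Lambda\}$. As $\partial_\xi^2\psi$ is a non-negative measure, it follows that
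\begin{equation}\label{eq:psi}
\int_{\nu^\perp}\psi\,\partial_\xi^2\chi\,d\theta\geq c\qquad\text{for every unit vector }\xi\in\nu^\perp.
\end{equation}

\emph{Step 2: Derivatives of $H$.} By compactness, there are $\delta>0$ and a neighbourhood of $(x,0)$ of uniform size on which $z+s(\theta-\nu)\in Q_\alpha L$ for all $|\theta|\leq2\Lambda$ and $\delta\leq s\leq2\delta$. Let $\zeta$ be smooth, with $\zeta(s)=0$ for $s\leq\delta$ and $\zeta(s)=1$ for $s\geq2\delta$. On that neighbourhood, up to an additive constant,
\begin{equation}\label{eq:Hsmooth}
H(z,\alpha)=\iint\chi(\theta)\zeta(s)\mathbf 1_{Q_\alpha L}\bigl(z+s(\theta-\nu)\bigr)\,ds\,d\theta=\int_L\kappa(Q_\alpha y-z)\,dy.
\end{equation}
Here $\kappa(s(\theta-\nu))=\chi(\theta)\zeta(s)s^{1-n}$, extended by zero, is smooth on $\R^n$. Thus $H$ is smooth, with uniform bounds on its derivatives. The last integral does not depend on $\alpha$ if $L$ is replaced by $B^n$. Consequently,
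\begin{equation}\label{eq:mixed}
|\partial_\alpha^2H|+|\partial_\alpha\nabla_zH|\leq C|L\triangle B^n|\leq C\eta.
\end{equation}

Next, let $\xi\in\nu^\perp$ be a unit vector. In~\eqref{eq:Hsmooth}, replacing $z=x$ by $x+a\xi$ amounts to replacing $\chi(\theta)$ by $\chi(\theta-a\xi/s)$. For $b\geq2\delta$, the integral $\int_0^b\zeta(s)s^{-2}\,ds$ equals a constant minus $1/b$. Hence, by~\eqref{eq:psi},
\[
\partial_\xi^2H(x,0)=\int_{\nu^\perp}\partial_\xi^2\chi(\theta)\int_0^{1/\psi(\theta)}\frac{\zeta(s)}{s^2}\,ds\,d\theta=-\int_{\nu^\perp}\psi\,\partial_\xi^2\chi\,d\theta\leq-c.
\]
Since $H(\cdot,0)$ is concave, its Hessian is negative semidefinite, and we deduce that
\[
e\cdot D_z^2H(x,0)e\leq-c|e|^2+C(e\cdot\nu)^2.
\]
The spherical gradient of $h_L$ satisfies $|\nabla h_L|^2=|x_L|^2-h_L^2\leq C\eta$. As $2e\cdot\nu=h_{L^+}(\nu)-h_{L^-}(\nu)$, this gives $(e\cdot\nu)^2\leq C\eta\eps^2$.

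\emph{Step 3: Conclusion.} We apply Taylor's formula at $(\bar x,0)$. For small $\eps_0$, the matrix $D_z^2H$ at the intermediate points is as close as we wish to $D_z^2H(x,0)$. Using~\eqref{eq:mixed}, and Young's inequality for the mixed term, we find
\[
\frac{H(\bar x+e,\eps)+H(\bar x-e,-\eps)}2\leq H(\bar x,0)-c|e|^2+C\eta\eps^2.
\]
Since $(1+m)L\supseteq L+cmB^n$, for $|\theta|\leq2\Lambda$ we have
\[
(1+m)\ell_L(x,\theta-\nu)=\ell_{(1+m)L}(\bar x,\theta-\nu)\geq\ell_L(\bar x,\theta-\nu)+cm.
\]
Therefore $(1+m)H(x,0)\geq H(\bar x,0)+cm$, and the first expression in~\eqref{eq:H} is at most $-cm-c|e|^2+C\eta\eps^2$.

It remains to bound $|e|$ from below. Write $Q=Q_\eps$. The points $Q^{-1}x^+$ and $Qx^-$ belong to $L$, and so
\begin{align*}
2m\,h_L(\nu)&\leq\bigl(x^+-Q^{-1}x^++x^--Qx^-\bigr)\cdot\nu\\
&=\bigl((2\Id-Q-Q^{-1})\bar x+(Q-Q^{-1})e\bigr)\cdot\nu\leq C\eps^2+2\eps|e|.
\end{align*}
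Thus $|e|\geq c\eps(\mu-C)_+$, which proves~\eqref{eq:second}.
\end{proof}

\begin{proof}[Completing the proof of Theorem~\ref{thm:main}]
Let $m(t)$ and $\mu(t)$ be given by~\eqref{eq:m} with $L=K_t$, $t\geq t_0$. They are locally Lipschitz. Equation~\eqref{eq:support} also holds for $Q_{\pm\eps}K_t$. Hence, wherever $m$ is differentiable, $m'(t)$ is the left-hand side of~\eqref{eq:second} divided by $h_{K_t}(\nu)$. By Lemma~\ref{lem:second} and part (ii),
\[
\mu'\leq-c\mu-c(\mu-C)_+^2+Ce^{-2t/(n+2)}\qquad\text{for almost every }t\geq t_0.
\]
The quadratic term gives $\mu(t)\leq C(1+(t-t_0)^{-1})$, whatever the value of $\mu(t_0)$. The linear term then gives
\[
\mu(t)\leq\bar\mu(t):=Ce^{-ct}\bigl(1+(t-t_0)^{-1}\bigr),\qquad t>t_0,
\]
with constants independent of $\eps$ and of the plane of rotation.

Let $h$ be the restriction of $h_{K_t}$ to a great circle, parametrized by arc length. Rotating in the plane of this circle, we get $h(\alpha+\eps)+h(\alpha-\eps)-2h(\alpha)\leq2\bar\mu\eps^2h(\alpha)$. Letting $\eps\to0$, in the sense of distributions,
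\[
h''+h\leq R(t):=(1+2\bar\mu(t))\max_{\Sn}h_{K_t}.
\]
Thus the $1$-homogeneous extension of $R(t)-h_{K_t}$ is convex on every $2$-dimensional subspace, and so it is a support function. This means that $K_t$ is a summand of $R(t)B^n$ or, equivalently, that it slides freely inside this ball~\cite[Section~3.2]{schneider}. Since $t_0>0$ is arbitrary, this holds for every $t>0$, and the choice $t_0=1/2$ gives the bound for $t\geq1$. Together with Proposition~\ref{prop:smooth}, this proves (i).

It follows that $h_{K_t}\in C^{1,1}(\Sn)$ and that the principal radii $r_1,\ldots,r_{n-1}$ lie in $[0,R(t)]$ almost everywhere. By Urysohn's inequality, $\int\sum_ir_i\,d\sigma=(n-1)\int h_{K_t}\,d\sigma\geq n-1$. Hence
\[
\sum_i\int_{\Sn}|r_i-1|\,d\sigma\leq2\sum_i\int_{\Sn}(r_i-1)_+\,d\sigma\leq2(n-1)(R(t)-1).
\]
The radii are uniformly bounded for $t\geq1$, and (iii) follows.
\end{proof}

\section{Final remarks and extensions}\label{sec:final}

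\begin{remark}\label{rem:sharp}
Reversing time turns~\eqref{eq:pde} into the attractive aggregation equation. For that equation, bounded solutions are unique and $C^{1,\alpha}$ patches, $0<\alpha<1$, remain $C^{1,\alpha}$ until they collapse~\cite{bll,bglv}. Thus $\Phi_tK$ can be $C^{1,\alpha}$ only if $K$ is. In particular, if $K$ is a polytope, then $\Phi_tK$ is $C^1$ and uniformly convex for $t>0$, but it is never $C^{1,\alpha}$. Its radii of curvature are then not bounded away from zero, so (iii) fails for $p=\infty$. Notice also that all the approximating bodies $K^\tau_t$ are polytopes in this case. The regularization appears only in the limit.
\end{remark}

We conclude by showing that the continuum limit exists without convexity, although we no longer identify it with a Newtonian patch. Brock~\cite{brock1,brock2} extended $S_u^\tau$ to measurable sets, by moving each interval of a section as before and merging intervals when they meet, and then to non-negative functions through their level sets. He proved that:
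\begin{enumerate}
\renewcommand{\labelenumi}{\alph{enumi})}
\item $(S_u^\tau)_{\tau\geq0}$ is a semigroup of equimeasurable, order preserving maps, which are contractions in every $L^p$;
\item $\|\nabla S_u^\tau f\|_q\leq\|\nabla f\|_q$ for $1\leq q\leq\infty$, if $f$ is Lipschitz with compact support;
\item if $f$ is $b$-Lipschitz and supported in $aB^n$, then so is $S_u^\tau f$, and $\|S_u^\tau f-f\|_\infty\leq ab\tau$.
\end{enumerate}
We write $f^*$ for the symmetric decreasing rearrangement. The proof below follows the pattern of product formulas for nonlinear contraction semigroups in Hilbert space~\cite{brezis}.

\begin{proposition}\label{prop:functions}
Let $1\leq p<\infty$ and $0\leq f\in L^p(\R^n)$, and let $(u_m)$ be uniformly distributed. Then
\[
\Phi_tf=\lim_{m\to\infty}S_{u_m}^{t/m}\cdots S_{u_1}^{t/m}f
\]
exists in $L^p$ and does not depend on $(u_m)$. The maps $\Phi_t$ commute with $O(n)$ and have the properties (a)--(c). Moreover, $\Phi_tf\to f^*$ in $L^p$ as $t\to\infty$.
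\end{proposition}

\begin{proof}
By density and contractivity, it suffices to treat $f$ in the set $\mathcal X$ of non-negative $b$-Lipschitz functions supported in $aB^n$. This is a compact convex subset of $L^2$, on which all the $L^p$ topologies agree. Put $A_u^\delta=(\Id-S_u^\delta)/\delta$. By (c), $\|A_u^\delta g\|_2\leq M$ on $\mathcal X$ for a constant $M$. By contractivity, $\langle A_u^\delta g_1-A_u^\delta g_2,g_1-g_2\rangle\geq0$. More generally,
\begin{equation}\label{eq:monotone}
\langle A_u^\eps g_1-A_u^\delta g_2,\,g_1-g_2\rangle\geq-2M^2(\eps+\delta)\qquad\text{for }g_1,g_2\in\mathcal X.
\end{equation}
Indeed, by continuity we may assume that $\eps$ and $\delta$ are integer multiples of some $\gamma$. Then $A_u^\eps g_1$ is an average of values of $A_u^\gamma$ at points within distance $M\eps$ of $g_1$, and similarly for $A_u^\delta g_2$. The inequality for $A_u^\gamma$ gives~\eqref{eq:monotone}.

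Define $F^\tau(t)$ from $f$ as in~\eqref{eq:process}. These curves are $M$-Lipschitz in $L^2$. Letting $\eps\to0$ in~\eqref{eq:monotone}, we get for $g\in\mathcal X$ and almost every $t$
\[
\frac12\frac d{dt}\|F^\tau-g\|_2^2\leq-\langle A^\delta_{u^\tau(t)}g,\,F^\tau-g\rangle+2M^2\delta.
\]
The map $u\mapsto A_u^\delta g$ is continuous in $L^2$, because the maps $S_u^\delta$ are contractions and are conjugate to each other by rotations. Put $\bar A^\delta g=\int A_u^\delta g\,d\sigma(u)$. Integrating in time and using~\eqref{eq:equi}, we see that every subsequential limit $F$ of the $F^\tau$ satisfies
\begin{equation}\label{eq:evi}
\langle F'(t)+\bar A^\delta g,\,F(t)-g\rangle\leq2M^2\delta\qquad\text{for all }g\in\mathcal X,\ \delta>0,
\end{equation}
wherever it is differentiable. Suppose that two Lipschitz curves $F,G$ in $\mathcal X$ satisfy~\eqref{eq:evi}. Taking $g=(F(t)+G(t))/2$, adding the two inequalities, and letting $\delta\to0$ gives $\langle F'-G',F-G\rangle\leq0$. Hence such a curve is determined by its initial value. This proves that the limit exists, that it is independent of $(u_m)$, and that it is a semigroup. It commutes with $O(n)$, since orthogonal maps preserve uniform distribution. The other properties in (a)--(c) pass to the limit.

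For the last claim, let $J(g)=\int|x|^2g\,dx$ and $D(g,u)=J(g)-J(S_ug)$. The function $D$ is continuous and non-negative on $\mathcal X\times\Sn$, and it vanishes only if $g=S_ug$. On a line, the second moment of a finite union of intervals with lengths $l_i$ and centres $y_i$ decreases at the rate $2\sum l_iy_i^2$. This is at least twice its excess over the second moment of the centred interval of the same measure. By approximation and integration over lines and levels, $D(S_u^\tau g,u)\leq e^{-2\tau}D(g,u)$. Using~\eqref{eq:equi} once more, we obtain
\[
2\int_0^\infty\!\int_{\Sn}D(\Phi_tf,u)\,d\sigma(u)\,dt\leq J(f).
\]
Thus some limit point of $\Phi_tf$ as $t\to\infty$ is fixed by every $S_u$, and so it equals $f^*$. Since $\Phi_t$ is a contraction which fixes $f^*$, the whole curve converges to $f^*$.
\end{proof}

\end{document}
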